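\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ovt}{\,\overline{\otimes}\,}

\begin{document}

\title[]{W$^*$-superrigidity of the affine groups $\Z^d\rtimes\SL_d(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Connes' rigidity conjecture for the groups $\Z^d\rtimes\SL_d(\Z)$ with $d\geqslant 5$. Up to unitary conjugacy, every isomorphism from the II$_1$ factor of such a group onto the von Neumann algebra of a countable group is induced by a group isomorphism.
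\end{abstract}

\maketitle

\section{Introduction}

The left regular representation of a countable group $G$ generates the {\it group von Neumann algebra} $L(G)$. It is a II$_1$ factor exactly when $G$ is {\it icc}, that is, when $G$ is infinite and so are all its non-trivial conjugacy classes. The group $G$ is {\it W$^*$-superrigid} if every countable group $\Lambda$ with $L(\Lambda)\cong L(G)$ is isomorphic to $G$. A. Connes' rigidity conjecture \cite{Co82} predicted that this holds for all icc groups with property (T).

The first W$^*$-superrigid groups were constructed by A. Ioana, S. Popa and S. Vaes \cite{IPV10}, and the first ones with property (T) by I. Chifan, A. Ioana, D. Osin and B. Sun \cite{CIOS21}. In 2026 the conjecture was shown to fail in general \cite{OA26a},\cite{Zh26}, and a positive answer was announced for a class of property (T) lattices over local fields of characteristic zero \cite{OA26b}. The problem is now to decide which groups satisfy it.

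This paper deals with the groups $G=\Z^d\rtimes\SL_d(\Z)$, which for $d\geqslant 3$ are among the basic examples of icc groups with property (T). Having an infinite abelian normal subgroup, they are not commensurable with lattices in semisimple groups. Their factors are the group measure space factors $L(G)=L^{\infty}(\mathbb T^d)\rtimes\SL_d(\Z)$. The action $\SL_d(\Z)\curvearrowright\mathbb T^d$ is very rigid under orbit equivalence, by work of A. Furman \cite{Fu99} and of S. Popa and S. Vaes \cite{PV08}. To use this, one must first relate the Cartan subalgebra $A=L^{\infty}(\mathbb T^d)$ to an unknown group $\Lambda$ with $L(\Lambda)=L(G)$.

An unknown decomposition of a factor $M$ is encoded in its {\it comultiplication} $\Delta:M\rightarrow M\ovt M$ \cite{PV09},\cite{IPV10}, and the main difficulty is to locate $\Delta(A)$. A. Ioana did this in \cite{Io11b} for compact actions of groups with positive first $\ell^2$-Betti number, using the weak compactness technique of N. Ozawa and S. Popa \cite{OP07}. S. Popa and S. Vaes \cite{PV11} treated arbitrary actions of such groups, provided the group is weakly amenable. For $\SL_d(\Z)$, the boundary methods of R. Boutonnet, A. Ioana and J. Peterson \cite{BIP18} apply to weakly compact subalgebras. None of this covers our situation: the action on $\mathbb T^d$ is not weakly compact, and for $d\geqslant 3$ the group $\SL_d(\Z)$ has property (T) and is not weakly amenable.

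We locate $\Delta(A)$ by a different method and obtain the following.

\begin{theorem}\label{main} Let $d\geqslant 5$ and $G=\Z^d\rtimes\SL_d(\Z)$.

Then $G$ is W$^*$-superrigid. More precisely, if $\Lambda$ is any countable group and $\theta:L(G)\rightarrow L(\Lambda)$ is a $*$-isomorphism, then there are a group isomorphism $\delta:G\rightarrow\Lambda$ and a unitary $b\in L(\Lambda)$ such that $b\theta(u_s)b^*=v_{\delta(s)}$ for all $s\in G$.
\end{theorem}

Here $\{u_s\}_{s\in G}$ and $\{v_\lambda\}_{\lambda\in\Lambda}$ are the canonical unitaries. To our knowledge, W$^*$-superrigidity of $G$ was not known for any $d$. It follows that $\operatorname{Out}(L(G))=\operatorname{Out}(G)$ (see Remark \ref{out}). The assumption $d\geqslant 5$ comes only from the cocycle superrigidity theorem of \cite{PV08}, and we leave the cases $d=3,4$ open. We use nothing from \cite{OA26b}.

The proof follows the two-step plan of \cite{Io11b}. Write $M=L(G)=L(\Lambda)$. The first step, which is the main one, shows that a corner of $\Delta(A)$ embeds into $M\ovt A$ (see Section \ref{position}). If not, an entropy argument shows that the spectral measure of $\Delta(A)$ relative to $M\ovt A$ has positive dimension. A suitable random walk on $G$ then produces elements which act almost as the identity on the trace vector, although their Fourier coefficients are exponentially small in $\ell^2$. This contradicts a rapid decay estimate which holds for generic products in $\SL_d(\Z)$. We can pass to generic products because $\Delta(M)$ and $M\otimes 1$ together span $M\ovt M$.

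In the second step we use the ultrapower technique of \cite{Io11a},\cite{DHI16} to find an abelian normal subgroup $\Sigma<\Lambda$ such that $L(\Sigma)$ is conjugate to $A$ (see Section \ref{conjugacy}). Cocycle superrigidity then identifies $\Lambda$ with $G$ (see Section \ref{final}).

\section{Preliminaries}

All tracial von Neumann algebras are assumed to have separable predual. We fix $d\geqslant 2$ and put $\Gamma=\SL_d(\Z)$, $G=\Z^d\rtimes\Gamma$, $M=L(G)$ and $A=L(\Z^d)$. We identify $A$ with $L^{\infty}(X)$, where $X=\R^d/\Z^d$, by $u_m(t)=\exp(2\pi i\langle m,t\rangle)$. Then $M=A\rtimes\Gamma$ for the action $g\cdot t=(g^T)^{-1}t$. For $t\in X$, we let $|t|$ be the distance from $t$ to $0$ in the supremum metric.

\subsection{Intertwining-by-bimodules} We use the following forms of S. Popa's criterion.

\begin{theorem}\label{inter}\cite{Po03} For von Neumann subalgebras $P,Q$ of a tracial von Neumann algebra $\mathcal M$, the following are equivalent:
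\begin{itemize}
\item There are a normal $*$-homomorphism $\phi:P\rightarrow\mathbb M_r(Q)$ and a non-zero $y\in\mathbb M_{1,r}(\mathcal M)$ with $xy=y\phi(x)$ for all $x\in P$.
\item $P'\cap\langle\mathcal M,e_Q\rangle$ contains a non-zero projection of finite trace.
\item No sequence $a_n\in\mathcal U(P)$ satisfies $\|E_Q(xa_ny)\|_2\rightarrow 0$ for all $x,y\in\mathcal M$.
\end{itemize}
In this case we write $P\prec Q$.
\end{theorem}

If $P\prec Q$, then $Q'\cap\mathcal M\prec P'\cap\mathcal M$ \cite[Lemma 3.5]{Va07}. Two Cartan subalgebras $P,Q$ of a II$_1$ factor with $P\prec Q$ are unitarily conjugate \cite[Theorem A.1]{Po01}.

Suppose that $\mathcal M=N\rtimes\Gamma$. For a finite set $F\subset\Gamma$, let $P_F$ be the projection of $L^2(\mathcal M)$ onto $\bigoplus_{g\in F}u_gL^2(N)$. We call a bounded set $Y\subset\mathcal M$ {\it tight} if $\sup_{x\in Y}\|x-P_Fx\|_2\rightarrow 0$ as $F\uparrow\Gamma$. If $Y$ is tight, so is $Yx$ for each $x\in\mathcal M$. The next fact is well known.

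\begin{lemma}\label{tight} If $B\subset\mathcal M$ satisfies $B\prec N$ and $\mathcal N_{\mathcal M}(B)'\cap\mathcal M=\mathbb C1$, then the unit ball $(B)_1$ is tight.
\end{lemma}

{\it Proof.} The finite trace projections $p\in B'\cap\langle\mathcal M,e_N\rangle$ form a directed set. Its supremum is non-zero and commutes with $\mathcal N_{\mathcal M}(B)$ and with the right action of $\mathcal M$. Hence it equals $1$. For such $p$ and $x\in(B)_1$ we have $\|x-P_Fx\|_2\leqslant\|(1-p)1\|_2+\|(1-P_F)p\|_{2,\Tr}$, and the lemma follows.\hfill$\blacksquare$

\subsection{The comultiplication} Let $\Lambda$ be a countable icc group. Define $\Delta:L(\Lambda)\rightarrow L(\Lambda)\ovt L(\Lambda)$ by $\Delta(v_\lambda)=v_\lambda\otimes v_\lambda$. The range of $\Delta$ has trivial relative commutant. We write $C(H)$ for the centralizer in $\Lambda$ of a subset $H$.

\begin{theorem}\label{dhi}\cite{Io11a},\cite[Theorem 4.1]{DHI16} Let $P,Q\subset L(\Lambda)$ be von Neumann subalgebras with $\Delta(P)\prec L(\Lambda)\ovt Q$.

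Then there is a decreasing sequence of subgroups $H_k<\Lambda$ such that $P\prec L(H_k)$ for all $k$, and $Q'\cap L(\Lambda)\prec L(\bigcup_kC(H_k))$.
\end{theorem}

\begin{theorem}\label{ipv}\cite[Theorem 3.3]{IPV10} Let $w\in L(\Lambda)\ovt L(\Lambda)$ be a unitary. Assume that the flip of $w$ is a scalar multiple of $w$, and that $(\Delta\otimes\mathrm{id})(w)(w\otimes 1)$ is a scalar multiple of $(\mathrm{id}\otimes\Delta)(w)(1\otimes w)$.

Then $w=\Delta(b^*)(b\otimes b)$ for some unitary $b\in L(\Lambda)$.
\end{theorem}

\subsection{Cocycle superrigidity}\label{cocycles} Let $\tilde\Gamma$ be the group of affine maps $x\mapsto g\cdot x+t$ of $\R^d$, where $g\in\Gamma$ and $t\in\Z^d$. Let $Z<\tilde\Gamma$ be the subgroup of translations. Denote the quotient maps by $\tilde\Gamma\ni h\mapsto\bar h\in\Gamma$ and $\R^d\ni x\mapsto\bar x\in X$. S. Popa and S. Vaes proved that $\tilde\Gamma\curvearrowright\R^d$ is $\mathcal U_{\mathrm{fin}}$-cocycle superrigid for $d\geqslant 5$. For cocycles lifted from $X$, this says the following.

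\begin{theorem}\label{pv}\cite[Theorem 1.3]{PV08} Assume that $d\geqslant 5$. Let $\mathcal G$ be a closed subgroup of the unitary group of a II$_1$ factor, for instance a countable group. Let $c:\Gamma\times X\rightarrow\mathcal G$ be a measurable cocycle.

Then there are a homomorphism $\delta:\tilde\Gamma\rightarrow\mathcal G$ and a measurable map $\varphi:\R^d\rightarrow\mathcal G$ such that $c(\bar h,\bar x)=\varphi(hx)^{-1}\delta(h)\varphi(x)$ for all $h\in\tilde\Gamma$ and almost all $x\in\R^d$.
\end{theorem}

We will use three standard facts. The group $\tilde\Gamma$ is perfect for $d\geqslant 3$. Every amenable normal subgroup of $\Gamma$ lies in $\{\pm1\}$. Every non-trivial normal subgroup $K<\tilde\Gamma$ satisfies $K\cap Z=kZ$ for some $k\geqslant 1$, because $Z$ is its own centralizer.

\subsection{Generic products in $\SL_d(\Z)$} The next lemma says that a generic product $g\gamma h$ almost determines $g$. Its construction follows H. Abels, G. Margulis and G. Soifer \cite{AMS95}.

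\begin{lemma}\label{generic} For every $\eta>0$ there are $q,C_0\geqslant 1$, elements $\gamma_i\in\Gamma$ and sets $E_i,V_i\subset\Gamma$, for $1\leqslant i\leqslant q$, such that:
\begin{enumerate}
\item Each $g\in\Gamma$ lies outside at most $\eta q$ of the sets $E_i$, and outside at most $\eta q$ of the sets $V_i$.
\item For all $i$, all $t\in\Gamma$ and all $R\geqslant 1$, there are at most $C_0R^d$ elements $g\in E_i$ with $\log\|g\|\leqslant R$ and $t\in g\gamma_iV_i$.
\end{enumerate}
\end{lemma}

{\it Proof.} For $1\leqslant j<d$, write $g^{(j)}$ for the $j$-th exterior power of a matrix $g$. Fix $q\geqslant d4^d/\eta$. These representations are absolutely irreducible, and $\Gamma$ is Zariski dense in the connected group $\SL_d$. So we can choose $s_1,\dots,s_q\in\Gamma$ successively such that, for each $j$, any $\binom dj^2$ of the operators $s_i^{(j)}$ form a basis of $\operatorname{End}(\bigwedge^j\R^d)$. Hence there is $\varepsilon>0$ such that, for all $j$ and all operators $a,b$, the inequality $\|as_i^{(j)}b\|\geqslant\varepsilon\|a\|\|b\|$ fails for at most $4^d$ indices $i$.

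Let $\gamma_0\in\Gamma$ be a symmetric matrix with all minors positive, such as the Pascal matrix $\big(\binom{a+b}{a}\big)_{0\leqslant a,b<d}$. By the Perron--Frobenius theorem, the normalized powers of $\gamma_0^{(j)}$ converge to a rank one projection $\pi_j$. Put
\begin{align*}
E_i&=\{g:\|(gs_i)^{(j)}\pi_j\|\geqslant\varepsilon\|g^{(j)}\|\text{ for all }j\},\\
V_i&=\{h:\|\pi_j(s_ih)^{(j)}\|\geqslant\varepsilon\|h^{(j)}\|\text{ for all }j\}.
\end{align*}
Then (1) holds. Note that $\|a\pi_jb\|=\|a\pi_j\|\|\pi_jb\|$. So if $\gamma_i=s_i\gamma_0^ks_i$ with $k$ fixed and large, there is $C$ such that
\begin{equation}\label{additive}
\|g^{(j)}\|\,\|(g^{-1}t)^{(j)}\|\leqslant C\|t^{(j)}\|\quad\text{whenever }g\in E_i,\ t\in g\gamma_iV_i,\ 1\leqslant j<d.
\end{equation}

Fix $t$ and write $t=k_1ak_2$, where $k_1,k_2\in\operatorname{SO}(d)$ and $a$ is diagonal with entries $a_1\geqslant\dots\geqslant a_d>0$. For $g$ as in (2), write $k_1^{-1}g=bk_3$, where $k_3\in\operatorname{SO}(d)$ and $b$ is upper triangular with positive diagonal. Applying $(b^{-1}a)^{(j)}$ to $e_1\wedge\dots\wedge e_j$ gives $\|(g^{-1}t)^{(j)}\|\geqslant\|t^{(j)}\|/(b_{11}\cdots b_{jj})$. By \eqref{additive}, $\|b^{(j)}\|\leqslant Cb_{11}\cdots b_{jj}$. For $l>j$, the minor of $b$ with rows $1,\dots,j$ and columns $1,\dots,j-1,l$ now gives $|b_{jl}|\leqslant Cb_{jj}$.

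Thus $g\in k_1\operatorname{diag}(b_{jj})\mathcal K$ for a fixed compact set $\mathcal K\subset\SL_d(\R)$. Also $|\log b_{jj}|\leqslant dR$. So the elements counted in (2) are covered by $O(R^d)$ left translates of a fixed compact set. Since $\Gamma$ is discrete, (2) follows.\hfill$\blacksquare$

From now on we fix the data of Lemma \ref{generic} for $\eta=10^{-16}$. Concatenation makes the exceptional probabilities exponentially small, as with the Schottky sets of \cite{Go22}.

\begin{lemma}\label{long} There is $C_1$ with the following property. Let $i_1,j_1,\dots,i_k,j_k$ be independent and uniform in $\{1,\dots,q\}$, and let $\gamma=\gamma_{j_1}^{-1}\gamma_{i_1}\cdots\gamma_{j_k}^{-1}\gamma_{i_k}$. Then there are sets $E,V\subset\Gamma$, depending on these indices, such that:
\begin{enumerate}
\item $\mathbb P(g\notin E)\leqslant 10^{-6k}$ and $\mathbb P(g\notin V)\leqslant 10^{-6k}$ for every $g\in\Gamma$.
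\item $\sum_{g\in E,\,\log\|g\|\leqslant R}1_{g\gamma V}\leqslant C_1(R+k)^{d+1}$ for every $R\geqslant 1$.
\end{enumerate}
\end{lemma}

{\it Proof.} For $1\leqslant r\leqslant k$ write $\gamma=\alpha_r\gamma_{i_r}\beta_r$, splitting the word at its letter $\gamma_{i_r}$. Let $E$ consist of the $g$ such that $g\alpha_r\in E_{i_r}$ for more than $k/2$ values of $r$. Let $V$ consist of the $h$ such that $\beta_rh\in V_{i_r}$ for more than $k/2$ values of $r$.

Given all indices to the left of $i_r$, the probability that $g\alpha_r\notin E_{i_r}$ is at most $\eta$. Hence $\mathbb P(g\notin E)\leqslant 2^k\eta^{k/2}\leqslant 10^{-6k}$. The same argument from the right applies to $V$.

If $t=g\gamma h$ with $g\in E$ and $h\in V$, then for some $r$ we have both $g\alpha_r\in E_{i_r}$ and $t\in g\alpha_r\gamma_{i_r}V_{i_r}$. As $\log\|\alpha_r\|=O(k)$, assertion (2) follows from Lemma \ref{generic}.\hfill$\blacksquare$

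\subsection{A random walk on $G$}

\begin{lemma}\label{walk} There is $\sigma>0$ such that for every $\rho>0$ there is a finitely supported symmetric probability measure $\mu$ on $G$ with the following property. Let $s_1,\dots,s_l$ be independent with law $\mu$, and write $s_1\cdots s_l=gm$ with $g\in\Gamma$ and $m\in\Z^d$. Let $\E'$ be the conditional expectation given the images of $s_1,\dots,s_l$ in $\Gamma$. Then
$$\E\,|\E'u_m(t)|^2\leqslant\rho^l|t|^{-\sigma}\quad\text{for all }t\in X\setminus\{0\}.$$
\end{lemma}

{\it Proof.} Apply \cite[Lemma 4.2]{EM04} to a simple random walk on $\Gamma$ and pass to convolution powers. We get $\sigma>0$ and, for every $\rho$, a finitely supported symmetric probability measure $\mu_0$ on $\Gamma$ such that $\int\|g\cdot x\|_\infty^{-\sigma}\,d\mu_0(g)\leqslant\rho\|x\|_\infty^{-\sigma}$ on $\R^d\setminus\{0\}$. Let $\mu_1$ be the uniform measure on a symmetric box in $\Z^d$, and put $\phi=\int u_m\,d\mu_1(m)$. If the box is large enough, then
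\begin{equation}\label{drift}
|\phi(t)|^2\int|g\cdot t|^{-\sigma}\,d\mu_0(g)\leqslant\rho|t|^{-\sigma}\quad\text{for all }t\neq 0.
\end{equation}
Indeed, on a fixed neighborhood of $0$ this follows from the choice of $\mu_0$. Outside it the integral is bounded, and $\phi$ tends uniformly to $0$ as the box grows.

Put $\mu=\mu_1*\mu_0*\mu_1$, and let $g_i$ be the image of $s_i$ in $\Gamma$. Given the $g_i$, the vector $m$ is a sum of independent terms. Among these are $(g_{i+1}\cdots g_l)^{-1}m_i$ for $1\leqslant i\leqslant l$, where $m_i$ has law $\mu_1$. Hence $|\E'u_m(t)|\leqslant\prod_{i=1}^l|\phi(g_{i+1}\cdots g_l\cdot t)|$. Since $|\cdot|^{-\sigma}\geqslant 1$ on $X$, iterating \eqref{drift} finishes the proof.\hfill$\blacksquare$

\subsection{Square roots along a decreasing sequence of algebras} The last preliminary result replaces the Lebesgue differentiation theorem in a non-commutative setting. The trace is not assumed to be semifinite on $\mathcal Q$.

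\begin{lemma}\label{linear} Let $(\mathcal A,\Tr)$ be a semifinite von Neumann algebra. Let $\mathcal A_i$ be a decreasing sequence of von Neumann subalgebras with trace preserving conditional expectations $\mathcal E_i$, and put $\mathcal Q=\bigcap_i\mathcal A_i$. Let $\omega$ be a free ultrafilter on $\mathbb N$ and $P$ a bounded $\mathcal Q$-bimodular operator on $L^2(\mathcal A)$.

Then there is $z\in\mathcal Q$ such that
$$\lim_{i\rightarrow\omega}\langle P\mathcal E_i(\zeta)^{1/2},\mathcal E_i(\zeta)^{1/2}\rangle=\Tr(z\zeta)\quad\text{for all }\zeta\in L^1(\mathcal A)_+.$$
\end{lemma}

{\it Proof.} By \cite{Ra02} (see also \cite[Section 3]{AH14}), the Banach space ultrapower $L^1(\mathcal A)_\omega$ is the predual of a von Neumann algebra $\tilde{\mathcal A}$ which contains $\mathcal A$ as a C$^*$-subalgebra. Moreover, the standard form of $\tilde{\mathcal A}$ is $L^2(\mathcal A)_\omega$, with square roots and the two actions of $\mathcal A$ computed coordinatewise.

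Let $E:\tilde{\mathcal A}\rightarrow\mathcal A$ be the adjoint of the map $\zeta\mapsto(\mathcal E_i(\zeta))_i$. It is normal, unital, positive and $\mathcal Q$-bimodular. Since $\mathcal E_i\circ E=E$ for all $i$, its range is $\mathcal Q$. Its support projection $p$ commutes with $\mathcal Q$. Thus $y\mapsto yp$ identifies $\mathcal Q$ with a von Neumann subalgebra of $p\tilde{\mathcal A}p$, onto which $E$ is a faithful normal conditional expectation.

Such an expectation induces an inclusion of standard forms \cite{Ta72}. In other words, $\psi^{1/2}\mapsto(\psi\circ E)^{1/2}$, for $\psi\in\mathcal Q_*^+$, extends to a $\mathcal Q$-bimodular isometry $V:L^2(\mathcal Q)\rightarrow L^2(\mathcal A)_\omega$. The operator $V^*PV$ is $\mathcal Q$-bimodular, so it equals a central element $z\in\mathcal Q$. Evaluating it at $\psi^{1/2}$, where $\psi=\Tr(\,\cdot\,\zeta)|_{\mathcal Q}$, gives the formula.\hfill$\blacksquare$

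\section{The position of $\Delta(A)$}\label{position}

This section proves our main technical result, which is valid for all $d\geqslant 2$.

\begin{theorem}\label{embed} Assume that $M=L(\Lambda)$ for a countable group $\Lambda$, and let $\Delta$ be the comultiplication of $\Lambda$. Then $\Delta(A)\prec M\ovt A$ inside $M\ovt M$.
\end{theorem}

Put $\mathcal M=M\ovt M$, $N=M\ovt A$ and $w_g=1\otimes u_g$, so that $\mathcal M=N\rtimes\Gamma$. Let $\mathcal M$ act on $\mathcal H=L^2(\mathcal M)$ on the left. Define a unitary representation of $G$ on $\mathcal H$ by
$$R_s\xi=\xi\Delta(u_s)^*.$$
Let $\mathcal A$ be the commutant of $N$ in $\mathbb B(\mathcal H)$. It is a copy of the basic construction, with trace $\Tr(T)=\sum_g\langle Tw_g,w_g\rangle$. It contains all $R_s$ and the projection $e$ onto $L^2(N)$, and $\Tr(Te)=\langle T1,1\rangle$ for $T\in\mathcal A$.

Let $p$ be the spectral measure on $X$ of $(R_m)_{m\in\Z^d}$. Then $\Tr(p(Y)e)$ is the Haar measure of $Y$. Let $\Pi$ be the spectral measure on $X$ of the representation $(\Ad R_m)_{m\in\Z^d}$ on $L^2(\mathcal A)$.

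We first show that if the theorem fails, then a spectral measure of positive dimension appears. The idea of magnifying a measure to produce an invariant object comes from fractal geometry (see e.g. \cite{Ho12}). The final contradiction is the one in M. Burger's proof of relative property (T) \cite{Bu91}.

\begin{lemma}\label{dimension} Assume that $\Delta(A)\nprec N$. Then there are $c,\theta>0$ and infinitely many $j\geqslant 1$ for which the following holds. There are $\xi\in\mathcal H$ and a positive measure $\nu$ on $X$ of mass at most $1$ such that:
\begin{enumerate}
\item $\|\xi\|\leqslant 1$ and $\langle\xi,1\rangle\geqslant c$.
\item $|\langle yR_m\xi,\xi\rangle|^2\leqslant\|y\|^2\int u_m\,d\nu$ for all $y\in N$ and $m\in\Z^d$.
\item $\nu(\{t:|t|<2^{-j}\})\leqslant 3^d2^{-\theta j}$.
\end{enumerate}
\end{lemma}

{\it Proof.} Let $\mathcal P_j$ be the partition of $X$ into dyadic cubes of side $2^{-j}$. The formula $\mathcal E_j(T)=\sum_{I\in\mathcal P_j}p(I)Tp(I)$ defines a trace preserving conditional expectation onto a subalgebra $\mathcal A_j\subset\mathcal A$. These algebras decrease to $\mathcal Q=\{R_m:m\in\Z^d\}'\cap\mathcal A$. Put $\zeta_j=\mathcal E_j(e)$. Then $0\leqslant\zeta_j\leqslant 1$, $\Tr(\zeta_j)=1$, and the support of $\zeta_j$ has trace at most $2^{dj}$. Let $H_j=-\Tr(\zeta_j\log_2\zeta_j)$.

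{\bf Claim.} $\limsup_jH_j/j>0$.

{\it Proof of the claim.} Suppose that $H_j=o(j)$. For $j'\geqslant j$, the difference $H_{j'}-H_j$ is the relative entropy of $\zeta_j$ with respect to $\zeta_{j'}$. Pinsker's inequality \cite[Theorem 5.5]{OP93} gives $\|\zeta_j-\zeta_{j'}\|_1^2\leqslant 2(H_{j'}-H_j)$. So there is an increasing sequence $(j_k)$ with
\begin{equation}\label{plateau}
\|\zeta_{j_k}-\zeta_{j_k+2k}\|_1\rightarrow 0.
\end{equation}
Put $\mathcal F_k=\mathcal E_{j_k+k}$ and fix a free ultrafilter $\omega$. For $\zeta\in L^1(\mathcal A)_+$ define a finitely additive measure on the Borel subsets of $X$ by
$$\kappa_\zeta(Y)=\lim_{k\rightarrow\omega}\|\Pi(Y)\mathcal F_k(\zeta)^{1/2}\|_2^2.$$
For $g\in\Gamma$ we compute $\kappa_{R_geR_g^*}$ in two ways.

By Lemma \ref{linear}, $\kappa_\zeta(Y)=\Tr(z_Y\zeta)$ for some $z_Y\in\mathcal A$. The automorphisms $\Ad w_h$ of $\mathcal A$, for $h\in\Gamma$, preserve $\Tr$ and commute with $\mathcal F_k$ and $\Pi(Y)$. Hence they fix $z_Y$. Thus $z_Y$ commutes with $\mathcal M$, and is right multiplication by an element of $\mathcal M$. As $R_g1$ is a unitary of $\mathcal M$, we have $\langle z_YR_g1,R_g1\rangle=\langle z_Y1,1\rangle$. This shows that $\kappa_{R_geR_g^*}=\kappa_e$.

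On the other hand, $\mathcal F_k(R_geR_g^*)=R_g\mathcal F_k^g(e)R_g^*$, where $\mathcal F_k^g$ is the expectation defined by the partition $\mathcal P'=g^{-1}\cdot\mathcal P_{j_k+k}$. There is a set $Y_k$ of Haar measure $1-O(2^{-k})$ on which $\mathcal P_{j_k+2k}$ refines $\mathcal P'$ and $\mathcal P'$ refines $\mathcal P_{j_k}$. The operator $e_k=p(Y_k)ep(Y_k)$ satisfies $\|e_k-e\|_1\rightarrow 0$, and
$$\mathcal F_k^g(e_k)=\mathcal F_k^g\mathcal E_{j_k}(e_k),\qquad\mathcal F_k^g\mathcal E_{j_k+2k}(e_k)=\mathcal E_{j_k+2k}(e_k).$$
By \eqref{plateau}, $\|\mathcal F_k^g(e)-\zeta_{j_k+2k}\|_1\rightarrow 0$. This also holds for $g=1$, so $\|\mathcal F_k^g(e)-\mathcal F_k(e)\|_1\rightarrow 0$. The Powers--St{\o}rmer inequality now gives $\kappa_{R_geR_g^*}=g_*\kappa_e$.

Therefore $\kappa_e$ is a $\Gamma$-invariant finitely additive probability measure. It gives full mass to every neighborhood of $0$, because $\mathcal F_k(e)^{1/2}\in\mathcal A_{j_k+k}$. It gives no mass to $\{0\}$, because $\Delta(A)\nprec N$ implies $\Pi(\{0\})=0$. Sending a small non-zero $t$ to the line it spans, we get a $\Gamma$-invariant probability measure on $\mathbb P^{d-1}(\R)$. No such measure exists.\hfill$\square$

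For $\theta>0$, let $f_j$ be the spectral projection of $\zeta_j$ for the interval $(0,2^{-\theta j}]$, and let $c_j=\Tr(f_j\zeta_j)$. By concavity, $H_j\leqslant\theta j+c_j(dj-\log_2c_j)$. By the claim, we can choose $\theta,c>0$ such that $c_j\geqslant c$ for infinitely many $j$. For such $j$ put
$$f=f_j,\qquad\xi=f1,\qquad\zeta=fef,\qquad\nu(Y)=\|\Pi(Y)\zeta\|_2^2.$$
Then $\nu(X)\leqslant 1$. Since $f\in\mathcal A_j$, we have $\langle\xi,1\rangle=\Tr(fe)=c_j$, which gives (1). For $y\in(N)_1$,
$$|\langle yR_m\xi,\xi\rangle|^2=|\langle fR_mf1,y^*\rangle|^2\leqslant\|efR_mf1\|^2=\Tr(R_m\zeta R_m^*\zeta)=\int u_m\,d\nu,$$
which is (2).

Finally, $\nu$ is the image of the joint spectral measure of $\zeta$, for the left and right actions of $p$, under the difference map. So the left side of (3) is at most $\sum\|p(I)\zeta p(I')\|_2^2$, summed over the pairs of equal or adjacent cubes $I,I'\in\mathcal P_j$. As $\zeta\geqslant 0$, each term is at most $\|p(I)\zeta p(I)\|_2\|p(I')\zeta p(I')\|_2$. The sum is thus at most $3^d\|\mathcal E_j(\zeta)\|_2^2=3^d\|f\zeta_j\|_2^2\leqslant 3^d2^{-\theta j}$.\hfill$\blacksquare$

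\vskip 0.05in
{\it Proof of Theorem \ref{embed}.} Suppose that $\Delta(A)\nprec N$, and take $c,\theta$ from Lemma \ref{dimension}. We construct two positive contractions $S,T$ on $\mathcal H$, and obtain incompatible bounds for $\langle T^lS^k\xi,1\rangle$.

{\bf Step 1.} {\it The operator $S$.} Let $\mathcal D$ be the $*$-algebra spanned by the operators $yR_s$, with $y\in N$ and $s\in G$. It is normalized by every $w_g$. Its weak closure contains the unitaries
$$W_\lambda:\eta\mapsto(v_\lambda\otimes 1)\eta\Delta(v_\lambda)^*,\qquad\lambda\in\Lambda.$$
They permute the basis $\{v_a\otimes v_b\}$ of $\mathcal H$ freely. Hence $v_\lambda\mapsto W_\lambda$ extends to a normal $*$-homomorphism $W:M\rightarrow\mathcal D''$. Its range commutes with $1\otimes M$, and $W(y)1=1\otimes\check y$, where $y\mapsto\check y$ is the anti-automorphism of $M$ with $\check v_\lambda=v_\lambda^*$. So for each $g\in\Gamma$, a unitary in $\mathcal D''$ maps the vector $w_g$ to $1$.

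By Kaplansky's theorem, there are contractions $D_i\in\mathcal D$ such that $D_iw_{\gamma_i}1$ is as close to $1$ as we wish. Put $S_0=\frac1q\sum_iD_iw_{\gamma_i}$ and $S=S_0^*S_0$. We choose the $D_i$ so that $\|S1-1\|\leqslant c/8$. Expanding the product, we get
\begin{equation}\label{expand}
S^k=\E(Dw_\gamma),\qquad D=\sum_ry_rR_{g_rm_r}.
\end{equation}
Here $\gamma$ is the random element of Lemma \ref{long}, $D$ is a contraction depending on the same indices, $y_r\in N$, $g_r\in\Gamma$ and $m_r\in\Z^d$. There is a constant $C\geqslant 1$, independent of $k$, such that
\begin{equation}\label{cost}
\sum_r\|y_r\|\leqslant C^k\quad\text{and}\quad|g_r\cdot t|\geqslant C^{-k}|t|\quad\text{for all }r\text{ and all }t\in X.
\end{equation}

{\bf Step 2.} {\it The operator $T$.} Put $\epsilon=(10^3C^2)^{-4}$, and take $\sigma$ from Lemma \ref{walk}. Choose an integer $J\geqslant 1$, and then $\rho\in(0,1)$, such that
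\begin{equation}\label{constants}
2^{-\theta J}\leqslant\epsilon\quad\text{and}\quad\rho\,(2^{2J}C^2)^\sigma\leqslant\epsilon.
\end{equation}
Let $\mu$ be the measure given by Lemma \ref{walk} for $\rho$. For $s$ in its support, choose contractions $x_s$ in the algebraic crossed product of $N$ by $\Gamma$, with $x_{s^{-1}}=x_s^*$ and $\|x_s-\Delta(u_s)\|_2\leqslant c/16$. Then $T=(\sum_s\mu(s)x_sR_s)^2$ is a positive contraction with $\|T1-1\|\leqslant c/8$. We have
$$T^l=\E(xR_{gm}),\qquad x=x_{s_1}\cdots x_{s_{2l}},\qquad gm=s_1\cdots s_{2l},$$
where the $s_i$ are independent with law $\mu$, $g\in\Gamma$ and $m\in\Z^d$. We take the $s_i$ independent of the indices in \eqref{expand}. The contraction $x$ has a finite Fourier expansion $x=\sum_hw_ha_h$, with $a_h\in N$ and $\log\|h\|=O(l)$. Note that $\sum_ha_h^*a_h\leqslant 1$.

{\bf Step 3.} {\it The lower bound.} Let $j\geqslant J$, $\xi$ and $\nu$ be as in Lemma \ref{dimension}. Put $n=\lfloor j/J\rfloor$, so that $Jn\leqslant j\leqslant 2Jn$. Consider the polynomial
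$$F(t)=\sum_{i=n}^{2n}\binom{2n}{i}t^i(1-t)^{2n-i}.$$
Its monomials have degrees between $n$ and $2n$, and the absolute values of its coefficients add up to at most $9^n$. Markov's inequality for the binomial distribution gives $0\leqslant 1-F(t)\leqslant\min\{1,2(1-t)\}$ on $[0,1]$. Hence $\|F(S)F(T)1-1\|\leqslant c/2$, and so $|\langle F(T)F(S)\xi,1\rangle|\geqslant c/2$. We can therefore fix $k,l\in[n,2n]$ with
\begin{equation}\label{lower}
|\E\langle xR_{gm}Dw_\gamma\xi,1\rangle|=|\langle T^lS^k\xi,1\rangle|\geqslant\tfrac c2\,81^{-n}.
\end{equation}

{\bf Step 4.} {\it Passing to generic products.} Let $\ell^\infty(\Gamma)$ act diagonally on $\mathcal H=\bigoplus_hw_hL^2(N)$. Average the conjugates of this representation under $(R_m)_{m\in\Z^d}$, using an invariant mean on $\Z^d$. We get a unital positive map $\Phi:\ell^\infty(\Gamma)\rightarrow\mathbb B(\mathcal H)$. Its range commutes with $N$ and with all $R_m$, $m\in\Z^d$, and $w_h\Phi(1_Y)w_h^*=\Phi(1_{hY})$ for $Y\subset\Gamma$.

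With $E,V$ as in Lemma \ref{long}, put
$$Q=\Phi(1_{\gamma V}),\qquad x_0=\sum_{h\in E}w_ha_h.$$
Lemma \ref{long}(1) and independence give
$$\E\|x-x_0\|_2^2\leqslant 10^{-6n},\qquad\E\|(1-Q)w_\gamma\xi\|^2\leqslant\E\langle\Phi(1_{\Gamma\setminus V})\xi,\xi\rangle\leqslant 10^{-6n}.$$
We have no useful bound on $\|x_0\|$. But $\|x_0\|_2\leqslant 1$, and $|\langle a\eta,1\rangle|\leqslant\|a\|_2\|\eta\|$ for all $a\in\mathcal M$ and $\eta\in\mathcal H$. Since $R_{gm}D$ is a contraction, it follows that
\begin{equation}\label{error}
\big|\E\langle xR_{gm}Dw_\gamma\xi,1\rangle-\E\langle x_0R_{gm}DQw_\gamma\xi,1\rangle\big|\leqslant 2\cdot 10^{-3n}.
\end{equation}

{\bf Step 5.} {\it The upper bound.} Fix the indices defining $\gamma$, and a term $y_rR_{g_rm_r}$ of $D$. Let $E_0$ be the set of $h\in E$ which occur in the Fourier expansion of some value of $x$. By Lemma \ref{long}(2), $\sum_{h\in E_0}w_hQw_h^*\leqslant L$, where $L=O(n^{d+1})$. Since $0\leqslant Q\leqslant 1$, this yields
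\begin{equation}\label{rd}
\Big\|\sum_{h\in E_0}w_hQ\eta_h\Big\|^2\leqslant L\sum_{h\in E_0}\|\eta_h\|^2\quad\text{for all }\eta_h\in\mathcal H.
\end{equation}
Put $m'=g_r^{-1}m+m_r\in\Z^d$, so that $R_{gm}R_{g_rm_r}=R_{gg_r}R_{m'}$. Put also $b_h=w_\gamma^*a_hy_rw_\gamma\in N$, so that $\sum_hb_h^*b_h\leqslant\|y_r\|^2$. Let $\E'$ be the conditional expectation of Lemma \ref{walk}, under which $g$ is constant. As $Q$ commutes with $N$ and $R_{m'}$, the vector $\eta=\E'(x_0R_{gm}y_rR_{g_rm_r}Qw_\gamma\xi)$ equals
$$R_{gg_r}\sum_{h\in E_0}w_hQw_\gamma\,\E'(b_hR_{m'}\xi).$$
Let $(\tilde b_h,\tilde m')$ be a conditionally independent copy of $(b_h,m')$. By \eqref{rd}, Lemma \ref{dimension}(2) and Jensen's inequality,
$$\|\eta\|^2\leqslant L\,\E'\Big\langle\sum_{h\in E_0}\tilde b_h^*b_hR_{m'-\tilde m'}\xi,\xi\Big\rangle\leqslant L\|y_r\|^2\Big(\int|\E'u_{m'}|^2\,d\nu\Big)^{1/2}.$$
Now $|\E'u_{m'}(t)|=|\E'u_m(g_r\cdot t)|$. Split the integral at $|t|=2^{-j}$. Lemma \ref{dimension}(3), Lemma \ref{walk}, \eqref{cost} and \eqref{constants} give
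$$\E\int|\E'u_{m'}|^2\,d\nu\leqslant 3^d2^{-\theta j}+\rho^{2l}(2^jC^k)^\sigma\leqslant(3^d+1)\epsilon^n.$$
Summing over $r$ and averaging over the indices defining $\gamma$, we obtain
$$|\E\langle x_0R_{gm}DQw_\gamma\xi,1\rangle|\leqslant L^{1/2}C^{2n}\big((3^d+1)\epsilon^n\big)^{1/4}=O(n^{d+1}10^{-3n}).$$
Together with \eqref{lower} and \eqref{error}, this gives $81^{-n}=O(n^{d+1}10^{-3n})$. The implied constant does not depend on $j$, since $S$ and $T$ were chosen first. Letting $j\rightarrow\infty$ gives a contradiction.\hfill$\blacksquare$

\section{Conjugacy of $A$ to the algebra of a normal subgroup}\label{conjugacy}

From now on, $d\geqslant 5$ and $M=L(\Lambda)$. In particular, $\Lambda$ is icc. We deduce the following from Theorem \ref{embed}.

\begin{theorem}\label{normal} There is an abelian normal subgroup $\Sigma<\Lambda$ such that $L(\Sigma)$ is unitarily conjugate to $A$.
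\end{theorem}

We first show that an amenable normal subgroup cannot be much larger than $A$.

\begin{lemma}\label{amenable} If $\Sigma<\Lambda$ is an amenable normal subgroup and $A\prec L(\Sigma)$, then $L(\Sigma)\prec A$.
\end{lemma}

{\it Proof.} Put $\bar\Lambda=\Lambda/\Sigma$ and $\mathcal B=A'\cap\langle M,e_{L(\Sigma)}\rangle$. Conjugation by the right action of $\Lambda$ on $L^2(M)$ defines an action $\beta:\bar\Lambda\curvearrowright\mathcal B$, whose fixed point algebra is $A'\cap M=A$. It commutes with the action $(\Ad u_g)_{g\in\Gamma}$. We have $\Tr(T)=\sum_{a\in\bar\Lambda}\langle\beta_a(T)1,1\rangle$ for $T\geqslant 0$.

Disintegrate $\mathcal B=\int_X\mathcal B_x\,dx$ over its central subalgebra $A$. Then $\bar\Lambda$ acts ergodically on almost every $\mathcal B_x$. For a projection $f\in\mathcal B_x$, the sum $\sum_a\beta_a(f)$ is thus a scalar $c(f)\in[0,\infty]$, and $c(f)\geqslant 1$ if $f\neq 0$. By hypothesis and ergodicity of $\Gamma\curvearrowright X$, almost every $\mathcal B_x$ has a non-zero projection $f$ with $c(f)<\infty$. As $c$ is additive, we can take $f$ minimal. Hence $\mathcal B_x$ is a direct sum of type I factors, which $\bar\Lambda$ permutes transitively.

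Let $\mathbb B(\mathcal K)$ be the summand containing $f$, and let $F<\bar\Lambda$ be its stabilizer. Then $F$ acts on $\mathcal K$ by an irreducible projective representation with square summable coefficients. Such a representation extends to a normal representation of a twisted group von Neumann algebra, which is finite. So $\dim\mathcal K<\infty$ and $|F|=c(f)\dim\mathcal K<\infty$. The conjugacy class of $F$ is a $\Gamma$-invariant function of $x$ with countably many values, hence constant.

We can therefore identify the center of $\mathcal B$ with $L^\infty(X\times\bar\Lambda/F)$, in such a way that $\Tr$ is $|F|$ times the product of Haar measure and counting measure. The group $\Gamma$ acts by $g(x,a)=(g\cdot x,c_0(g,x)a)$. Here $c_0$ is a cocycle into the countable group $\mathcal G$ of $\bar\Lambda$-equivariant permutations of $\bar\Lambda/F$. Note that $\mathcal G$ acts freely on $\bar\Lambda/F$.

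Apply Theorem \ref{pv} to $c_0$ to get $\delta$ and $\varphi$. Fix $a_0\in\bar\Lambda/F$ and put $\iota(x)=(\bar x,\varphi(x)^{-1}a_0)$ for $x\in\R^d$. Then
\begin{equation}\label{iota}
\bar h\,\iota(x)=(\overline{hx},\varphi(hx)^{-1}\delta(h)a_0)\quad\text{for }h\in\tilde\Gamma.
\end{equation}
Let $K=\ker\delta$, and let $\bar K$ be its image in $\Gamma$. If $K$ is non-trivial, it contains some $kZ$. By \eqref{iota}, the image of $\iota$ is then a $\bar K$-invariant set of finite positive measure. So $L(\bar K)\prec L(\Sigma)$, and $\bar K$ is amenable. In all cases, $\bar K\subset\{\pm1\}$.

Let $z\in\mathcal B$ be the indicator function of $\iota([0,1)^d)$. Suppose that $y\in\R^d$ and that $(\bar y,a)$ lies in $g\,\iota([0,1)^d)$. By \eqref{iota}, $a=\varphi(y)^{-1}\delta(h)a_0$ for some $h$ with $\bar h=g$. This determines $\delta(h)$, and hence determines $g$ modulo $\bar K$. Thus $\sum_gu_gzu_g^*\leqslant 2$, and so $\sum_g\langle zu_g,u_g\rangle\leqslant 2$. If $\mathcal J$ is the canonical conjugation of $L^2(M)$, this says that $\mathcal Jz\mathcal J$ is a non-zero projection of finite trace in $L(\Sigma)'\cap\langle M,e_A\rangle$.\hfill$\blacksquare$

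\vskip 0.05in
{\it Proof of Theorem \ref{normal}.} Call $Y\subset\Lambda$ tight if $\{v_\lambda\}_{\lambda\in Y}$ is tight in $M=A\rtimes\Gamma$. Right translates of tight sets are tight.

{\bf Claim.} For a subgroup $H<\Lambda$, we have $A\prec L(H)$ if and only if every tight set is covered by finitely many left cosets of $H$.

{\it Proof of the claim.} By Theorem \ref{embed} and Lemma \ref{tight}, $\Delta(\mathcal U(A))$ is tight in $(M\ovt A)\rtimes\Gamma$. So there are finite sets $F_k\subset\Gamma$, $k\geqslant 1$, such that
$$\sum_\lambda|\tau(av_\lambda^*)|^2\,\|v_\lambda-P_{F_k}v_\lambda\|_2^2\leqslant 8^{-k}\quad\text{for all }a\in\mathcal U(A).$$
The set $Y_0$ of all $\lambda$ with $\|v_\lambda-P_{F_k}v_\lambda\|_2^2\leqslant 2^{-k}$ for every $k$ is tight. Moreover, $\sum_{\lambda\in Y_0}|\tau(av_\lambda^*)|^2\geqslant 2/3$ for all $a\in\mathcal U(A)$. If finitely many left cosets of $H$ cover $Y_0$, then $A\prec L(H)$ by Theorem \ref{inter}.

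Conversely, assume that $A\prec L(H)$. Then there are $y,y_1,\dots,y_r\in M$, with $y\neq 0$, such that $(A)_1y\subset\sum_iy_i(L(H))_1$. Choose $\lambda_0$ with $\tau(yv_{\lambda_0}^*)\neq 0$. Let $Y$ be tight and $\varepsilon>0$. For some finite $F\subset\Gamma$, all $v_\lambda y$ with $\lambda\in Y\lambda_0^{-1}$ lie within $\varepsilon$ of $\sum_{g\in F}\sum_iu_gy_i(L(H))_1$ in $\|\cdot\|_2$. Hence they lie within $2\varepsilon$ of $\ell^2(F'H)$ for some finite $F'\subset\Lambda$. If $2\varepsilon<|\tau(yv_{\lambda_0}^*)|$, this forces $\lambda\lambda_0\in F'H$. So $Y\subset F'H$.\hfill$\square$

Define
$$\Sigma=\big\{\lambda\in\Lambda:\{t\lambda t^{-1}:t\in Y\}\text{ is finite for every tight }Y\subset\Lambda\big\}.$$
This is a normal subgroup. By the claim, a finite set $\Sigma_0$ lies in $\Sigma$ if and only if $A\prec L(C(\Sigma_0))$. Theorems \ref{embed} and \ref{dhi} give subgroups $H_k$ with $A\prec L(H_k)$ and $A\prec L(\bigcup_kC(H_k))$. The first condition gives $C(H_k)\subset\Sigma$, and then the second gives $A\prec L(\Sigma)$.

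We use the theorem of E. Kaniuth and M. Smith \cite{Ka69},\cite{Sm72}: if $L(H)$ has a non-zero abelian projection, then the elements of $H$ with finite conjugacy class form a finite index subgroup whose commutator subgroup is finite. It applies whenever $L(H)\prec A$.

Let $H<\Sigma$ be finitely generated. Then $A\prec L(C(H))$, and passing to relative commutants gives $L(H)\prec A$. So $H$ is amenable, and hence so is $\Sigma$. By Lemma \ref{amenable}, $L(\Sigma)\prec A$. By Lemma \ref{tight}, $\Sigma$ is tight. The definition of $\Sigma$ now shows that all conjugacy classes of the group $\Sigma$ are finite. Thus $[\Sigma,\Sigma]$ is a finite normal subgroup of the icc group $\Lambda$, and $\Sigma$ is abelian.

Finally, by the claim every tight set is covered by finitely many left cosets of $\Sigma$. So any $\lambda\in\Lambda$ with finitely many $\Sigma$-conjugates belongs to $\Sigma$. Hence $L(\Sigma)$ is maximal abelian, and is a Cartan subalgebra. Since $A\prec L(\Sigma)$, the two are unitarily conjugate.\hfill$\blacksquare$

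\section{Proof of Theorem \ref{main}}\label{final}

Identify $M$ with $L(\Lambda)$ through $\theta$. We are free to conjugate the family $\{v_\lambda\}$ by a unitary. By Theorem \ref{normal}, we may assume that $A=L(\Sigma)$ for an abelian normal subgroup $\Sigma<\Lambda$.

{\bf Step 1.} {\it The quotient $\Lambda/\Sigma$.} The group $\bar\Lambda=\Lambda/\Sigma$ acts on $A=L^\infty(X)$ by conjugation. We denote the action on $X$ by $*$. It is free and has the same orbits as the action of $\Gamma$ \cite{FM77}. Since $\Lambda$ is icc, every finite index subgroup of $\bar\Lambda$ acts ergodically.

Apply Theorem \ref{pv} to the cocycle $c:\Gamma\times X\rightarrow\bar\Lambda$ given by $g\cdot x=c(g,x)*x$. Define $\Psi:\R^d\rightarrow X$ by $\Psi(x)=\varphi(x)*\bar x$. Then $\Psi(hx)=\delta(h)*\Psi(x)$ for $h\in\tilde\Gamma$. Also, $\R^d$ has a countable partition into sets on which $\Psi$ is injective and measure preserving.

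If $\Psi(x')=a*\Psi(x)$ with $a\in\bar\Lambda$, then $x'=hx$ for some $h\in\tilde\Gamma$, and $a=\delta(h)$ by freeness. So the translates of the image of $\Psi$ by distinct cosets of $\delta(\tilde\Gamma)$ are disjoint. Hence $\delta(\tilde\Gamma)$ has finite index, and acts ergodically. It follows that $\Psi$ is essentially onto and that $\delta$ is onto. It also follows that the fibers of $\Psi$ are the orbits of $K=\ker\delta$. Therefore $K$ has a fundamental domain in $\R^d$ of Lebesgue measure $1$.

In particular $K$ is non-trivial, so $K\cap Z=kZ$ for some $k\geqslant 1$. Comparing covolumes, we see that the image of $K$ in $\Gamma$ is a normal subgroup of order $k^d$. Thus $k^d\leqslant 2$, and $K=Z$. So $\delta$ descends to an isomorphism $\Gamma\cong\bar\Lambda$, and $\Psi$ descends to an element of the full group which conjugates the two actions. This element is implemented by a unitary in $\mathcal N_M(A)$. After conjugating by it, we may assume that $\bar\Lambda=\Gamma$ and that
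\begin{equation}\label{lift}
v_\lambda\in\mathcal U(A)u_g\quad\text{whenever }\lambda\Sigma=g.
\end{equation}

{\bf Step 2.} {\it The subgroup $\Sigma$.} By \eqref{lift}, $\Gamma$ permutes the orthonormal basis $\{v_s\}_{s\in\Sigma}$ of $L^2(X)$. Let $s\in\Sigma$ be non-trivial, and let $Y_s\subset\Z^d\setminus\{0\}$ be the Fourier support of $v_s$. Take $m\in Y_s$, with stabilizer $\Gamma_m$. By Bessel's inequality applied to $u_m$, the $\Gamma_m$-orbit of $v_s$ is finite. Hence every point of $Y_s$ has a finite $\Gamma_m$-orbit, which gives $Y_s\subset\mathbb Qm$.

Choose $g\in\Gamma$ with $gm\notin\mathbb Qm$. The product $v_s\,u_gv_su_g^*$ is again some $v_{s'}$, and its Fourier support is $Y_s+gY_s$. This set lies on a line through the origin only if $Y_s=\{m\}$. So each $v_s$ is a scalar multiple of some $u_m$, and every $m$ occurs. The scalars define a $\Gamma$-invariant character of $\Z^d$, which must be trivial. Therefore
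\begin{equation}\label{base}
\Delta(u_m)=u_m\otimes u_m\quad\text{for all }m\in\Z^d.
\end{equation}

{\bf Step 3.} {\it The extension.} By \eqref{lift}, $\Delta(u_g)=\omega_g(u_g\otimes u_g)$ for $g\in\Gamma$, with $\omega_g\in\mathcal U(A\ovt A)$. View $\omega_g$ as a function from $X$ to $\mathcal U(A)$. Then $c(g,x)=\omega_g(g\cdot x)u_g$ is a cocycle with values in the closed subgroup $\mathcal G=\bigcup_g\mathcal U(A)u_g$ of $\mathcal U(M)$. Let $\varphi$ and $\delta$ be given by Theorem \ref{pv}, and let $\pi:\mathcal G\rightarrow\Gamma$ be the quotient map.

The set $\{(x,y):\pi\varphi(x)=\pi\varphi(y)\}$ has positive measure and is $\tilde\Gamma$-invariant. By Moore's theorem \cite[Section 2.2]{Zi84}, $\Gamma$ acts ergodically on $\R^d\times\R^d$. So $\pi\varphi$ is constant. After conjugating $\delta$, we may assume that $\varphi$ takes values in $\mathcal U(A)$. Then $\delta(h)\in\mathcal U(A)u_{\bar h}$.

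For $t\in Z$ we have $\delta(t)\in A$ and $u_g\delta(t)u_g^*=\delta(g\cdot t)$. The stabilizer of $t$ in $\Gamma$ acts ergodically on $X$. Indeed, given $m\neq 0$, choose $t'\in\Z^d$ with $\langle m,t'\rangle\neq 0$, and a non-zero $m'\in\Z^d$ orthogonal to $t$ and $t'$. The transvection $x\mapsto x+\langle m',x\rangle t'$ fixes $t$, and the orbit of $u_m$ under its powers is infinite. Hence $\delta|_Z$ is a $\Gamma$-invariant character, so it is trivial.

Thus $\varphi$ descends to $X$, and $\delta(h)=a_{\bar h}u_{\bar h}$ for a $1$-cocycle $a:\Gamma\rightarrow\mathcal U(A)$. As $\tilde\Gamma$ is perfect, Theorem \ref{pv} with target $\mathbb T$ shows that $a$ is a coboundary. Absorbing it into $\varphi$, we obtain a unitary $w\in A\ovt A$ such that
$$\Delta(u_s)=w(u_s\otimes u_s)w^*$$
for all $s\in\Gamma$. By \eqref{base}, this holds for all $s\in G$.

Since $G$ is icc, the families $\{u_s\otimes u_s\}_{s\in G}$ and $\{u_s\otimes u_s\otimes u_s\}_{s\in G}$ have trivial relative commutants. The symmetry and coassociativity of $\Delta$ therefore show that $w$ satisfies the hypotheses of Theorem \ref{ipv}. So $w=\Delta(b^*)(b\otimes b)$ for a unitary $b\in M$, and
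$$\Delta(bu_sb^*)=bu_sb^*\otimes bu_sb^*\quad\text{for all }s\in G.$$
Comparing Fourier coefficients, we see that $bu_sb^*=v_{\delta(s)}$ for an injective homomorphism $\delta:G\rightarrow\Lambda$. It is onto, because $\{bu_sb^*\}_{s\in G}$ is an orthonormal basis of $L^2(M)$.\hfill$\blacksquare$

\begin{remark}\label{out}
For $\Lambda=G$, the theorem says that the natural map $\operatorname{Out}(G)\rightarrow\operatorname{Out}(M)$ is onto. It is also injective. Suppose that $bu_sb^*=u_{\delta(s)}$ for all $s$, and let $F\subset G$ be the finite set on which the Fourier coefficients of $b$ have maximal modulus. Then $\delta(s)Fs^{-1}=F$ for all $s$. So $F^{-1}F$ is finite and conjugation invariant. Hence $F$ is a single point and $\delta$ is inner.
\end{remark}

\begin{remark}
Theorem \ref{embed} uses more than the fact that $\Delta$ is an embedding. The inclusion $G<\SL_{d+1}(\Z)$ gives an embedding of $M$ into $L^\infty(\mathbb T^{d+1})\rtimes\SL_{d+1}(\Z)$ for which $A\nprec L^\infty(\mathbb T^{d+1})$. What fails for this embedding is the construction of the operator $S$.
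\end{remark}

\end{document}
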